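\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^n}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Or}{\mathrm{Or}}
\newcommand{\conv}{\mathrm{conv}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm: strict} (strict decrease)}
\newtheorem*{thmB}{Theorem \ref{thm: conv} (convergence)}
\newtheorem*{corC}{Corollary \ref{cor: spectrum} (accumulation)}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title{Simplicial volume in higher-dimensional Dehn filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a finite-volume hyperbolic manifold of any dimension $n\ge3$ with toral cusps. Then every Dehn filling of $M$ has strictly smaller simplicial volume than $M$, and the difference tends to zero exactly when the fillings become long. This extends Thurston's theorem on volumes of $3$-manifolds to all dimensions and settles a problem of Fujiwara and Manning.
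\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $\ell^1$-seminorm of a real homology class is the infimum of $\sum|a_j|$ over the singular cycles $\sum a_j\sigma_j$ representing it. Its value on the fundamental class of a closed oriented manifold or pseudomanifold $Y$ is the \emph{simplicial volume} $\|Y\|$. A hyperbolic $n$-manifold $M$ of finite volume has simplicial volume $\Vol(M)/v_n$ relative to its cusps, where $v_n$ is the volume of the regular ideal simplex \cite{Gromov,Thurston}.

Thurston \cite{Thurston} proved that the volume of a cusped hyperbolic $3$-manifold drops under Dehn filling, and that the drop tends to zero for long fillings. This is why volumes of hyperbolic $3$-manifolds accumulate from below.

Toral cusps can be filled in every dimension. For $n\ge4$ the result is not a hyperbolic manifold, but it still has a simplicial volume. Fujiwara and Manning \cite{FM11} showed that for $2\pi$-fillings this number lies in $(0,\Vol(M)/v_n]$. They raised the problem of whether the rest of Thurston's picture survives: do the values approach the upper bound without reaching it? We show that they do.

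Thurston's argument uses the hyperbolic metric on the filled manifold. Without such a metric, we need a cycle that is more efficient than the standard one, which is spread uniformly over all large regular simplices. The difficulty is that regular simplices are rigid, and perturbing them destroys the gluing of their faces.

Our strategy resembles one in Chen's work on stable commutator length in graphs of groups \cite{Chen}. There a surface is cut into pieces carrying winding numbers. Certain pieces are counted as disks although their winding numbers do not vanish, and \emph{asymptotic promotion} shows that this optimistic count is achieved in a limit. The remaining error is left in the vertex groups. In our setting the pieces are simplices, cusp groups replace vertex groups, and the winding number of a vertex is its position along a filled circle.

\subsection{Statement of results}
Throughout, $M$ is a connected, oriented, complete hyperbolic $n$-manifold of finite volume, $n\ge3$, with $m\ge1$ cusps, all toral. Fix disjoint horoball neighborhoods of the cusps. Their boundaries are flat tori, of volumes $A_1,\dots,A_m$. In the $i$-th torus choose a subtorus $T_i$ of positive dimension, and let $\ell_i$ be the length of its shortest closed geodesic. The \emph{Dehn filling} $M(T)$ is obtained by removing the cusps and coning off every translate of every $T_i$. It is a closed manifold if all $T_i$ are circles, and a pseudomanifold in general. It is a \emph{$2\pi$-filling} if all $\ell_i>2\pi$.

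\subsubsection{Strict decrease}
Our main result holds for all fillings, long or short.

\begin{thmA}
There is a constant $c_n>0$ depending only on $n$ such that every Dehn filling satisfies
$$\|M(T)\|\le\frac{\Vol(M)}{v_n}-c_n\sum_{i=1}^m\frac{A_i}{\max(1,\ell_i)^{n-1}}.$$
\end{thmA}

For $n=3$ the exponent is optimal by the formula of Neumann--Zagier \cite{NZ}. We do not know whether it is optimal for $n\ge4$.

The saving has a simple source. Reflect a simplex in a vertical hyperplane perpendicular to a filled circle. This reverses its orientation and changes only the winding numbers of its vertices, so we would like to count the two simplices as canceling. Deep in the cusp this count is asymptotically correct, provided the vertices have a smooth joint density (Lemma \ref{lemma: promotion}). To obtain such a density we randomize the lengths of those \emph{edges} whose midpoints are deep in the cusp. The gluing conditions then fail, but only by an arbitrarily small amount (Lemma \ref{lemma: gluing}), and the cusp group absorbs the error.

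\subsubsection{Convergence}
In the other direction, long fillings lose little.

\begin{thmB}
For every $\epsilon>0$ there is $L$ such that $\|M(T)\|\ge \Vol(M)/v_n-\epsilon$ whenever all $\ell_i\ge L$.
\end{thmB}

\begin{corC}
The simplicial volumes of a sequence of fillings of $M$ converge to $\Vol(M)/v_n$ if and only if $\min_i\ell_i\to\infty$, and then each value occurs only finitely often. In particular, $\Vol(M)/v_n$ is the limit of a strictly increasing sequence of simplicial volumes of closed nonpositively curved $n$-manifolds.
\end{corC}

Thus simplicial volumes of closed aspherical $4$-manifolds have finite accumulation points, which appears to be new. Long manifold fillings also carry Einstein metrics \cite{Anderson,Bamler}, so the same holds for closed Einstein $n$-manifolds.

\subsection{Comparison with previous results}
The following was known about simplicial volumes of fillings.
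\begin{enumerate}
\item For $n=3$, strict decrease and convergence are due to Thurston \cite{Thurston}, and precise asymptotics to Neumann--Zagier \cite{NZ}.
\item For $2\pi$-fillings in all dimensions, $0<\|M(T)\|\le\Vol(M)/v_n$, by Fujiwara--Manning \cite{FM11}.
\item The non-strict upper bound needs no assumption on lengths, by Bucher--Burger--Frigerio--Iozzi--Pagliantini--Pozzetti \cite{BBFIPP}.
\item There are versions of (2) for relatively hyperbolic groups, by Franceschini \cite{Franceschini} and Petrosyan--Sun \cite{PS}.
\end{enumerate}
To our knowledge, neither strict decrease nor convergence was known for any $n\ge4$. Heuer--L\"oh \cite{HL} proved that simplicial volumes of closed $n$-manifolds are dense in $[0,\infty)$ for $n\ge4$, but their construction does not provide aspherical manifolds.

Section \ref{sec: background} is a form of the smearing argument of Gromov and Thurston; see \cite{BBI,FM11} for other treatments with cusps. The coned-off space in Section \ref{sec: conv} is that of Mosher--Sageev \cite{MS} and Fujiwara--Manning \cite{FM10}. The cocycle we put on it combines Sullivan's Euler cocycle \cite{Sullivan} with Kleiner's barycentric simplices \cite{Kleiner}. From \cite{Chen} we take the terms ``winding number'' and ``asymptotic promotion'', but we use none of its theorems.

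\subsection{Organization of the paper}
Section \ref{sec: background} expresses $\|M(T)\|$ through cocycles on $\HH$. In Section \ref{sec: chains} we perturb the smearing cycle inside a cusp and estimate the failure of the gluing conditions. Section \ref{sec: promotion} contains the promotion lemma and the proof of strict decrease. Section \ref{sec: conv} proves convergence.

\section{Background}\label{sec: background}

\subsection{Dehn fillings}
Write $M=\Gamma\backslash\HH$. Let $U=U_1\sqcup\dots\sqcup U_m$ be the closed cusp neighborhoods, and let $M_0$ be the closure of $M\setminus U$. Fix a horoball $H_i$ over $U_i$. Its stabilizer $P_i\le\Gamma$ is a lattice of translations. By \emph{the horoballs} we mean the $\Gamma$-translates of the $H_i$.

Formally, $M(T)=M_0\cup W_1\cup\dots\cup W_m$, where $W_i$ is the mapping cylinder of $\partial U_i\to\partial U_i/T_i$. Each $W_i$ deformation retracts to a torus of dimension at most $n-2$. Hence $H_n(M(T))\cong H_n(M_0,\partial M_0)$, and this defines the fundamental class $[M(T)]$. Let $\Lambda_i=\pi_1T_i\le P_i$, and let $N$ be the normal closure of the $\Lambda_i$ in $\Gamma$. Then $\pi_1M(T)$ is $Q=\Gamma/N$.

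\subsection{Bounded cocycles}
A \emph{$k$-cochain} on a set $X$ is a function $X^{k+1}\to\R$. The coboundary $\delta$ is the alternating sum over omitted arguments. Unless stated otherwise, cocycles have degree $n$.

Let $Y$ be a finite connected complex with fundamental group $Q$, and choose an equivariant map of sets $\widetilde Y\to Q$. An invariant cochain on $Q$ then gives a singular cochain on $Y$, by evaluation on the vertices of lifted simplices. The induced map on cohomology is independent of the choice. We use the following combination of Gromov's duality principle and mapping theorem.

\begin{thm}[Gromov \cite{Gromov}; see {\cite[Chapters 5 and 6]{Frigerio}}]\label{thm: duality}
The $\ell^1$-seminorm of $\alpha\in H_n(Y;\R)$ is the supremum of $\langle\bar F,\alpha\rangle$ over all $Q$-invariant cocycles $\bar F\colon Q^{n+1}\to[-1,1]$.
\end{thm}

Return to $Q=\Gamma/N$, and fix a $\Gamma$-equivariant Borel map $\pi\colon\HH\to Q$.

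\begin{definition}
A bounded, Borel, $\Gamma$-invariant cocycle $F$ on $\HH$ is \emph{$N$-periodic} if its value is unchanged when any single argument is moved by an element of $N$. It is \emph{discrete} if $F=\bar F\circ\pi$ for a bounded invariant cocycle $\bar F$ on $Q$.
\end{definition}

Discrete cocycles are $N$-periodic. They also have primitives at the cusps. Namely, let $\bar b_i(q_1,\dots,q_n)$ be the average of $p\mapsto\bar F(pN,q_1,\dots,q_n)$ with respect to an invariant mean on $P_i$. The cocycle identity gives $\delta\bar b_i=\bar F$. So $b_i=\bar b_i\circ\pi$ is a $P_i$-invariant Borel cochain on $\HH$ with
\begin{equation}\label{eqn: primitive}
\delta b_i=F,\qquad \|b_i\|_\infty\le\|F\|_\infty.
\end{equation}

\subsection{Smearing}
Let $G$ be the full isometry group of $\HH$, with orientation character $\sgn\colon G\to\{\pm1\}$. Fix $o\in\HH$. Normalize the bi-invariant Haar measure so that $g\mapsto go$ pushes it to hyperbolic volume. Then $\Gamma\backslash G$ has measure $\Vol(M)$. We identify a tuple of points with the geodesic simplex it spans. Every such $n$-simplex has volume at most $v_n$ \cite{HM}.

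Let $\Delta$ be a nondegenerate, positively oriented simplex. For a bounded, Borel, $\Gamma$-invariant $n$-cochain $F$, set
$$I_\Delta(F)=\frac1{\Vol(\Delta)}\int_{\Gamma\backslash G}\sgn(g)F(g\Delta)\,dg.$$
For a bounded Borel function $f$ on $M$, let $V_f$ be the cocycle that integrates the lift of $f$ over oriented simplices.

\begin{lemma}\label{lemma: smear}
Let $E$ be a bounded, Borel, $\Gamma$-invariant cocycle, and let $r\colon\HH\to\HH$ be Borel and $\Gamma$-equivariant.
\begin{enumerate}
\item $I_\Delta(\delta b)=0$ for every bounded, Borel, $\Gamma$-invariant $(n-1)$-cochain $b$.
\item $I_\Delta(E\circ r)=I_\Delta(E)$.
\item $I_\Delta(V_f)=\int_Mf$.
\end{enumerate}
\end{lemma}
\begin{proof}
Multiplying $g$ on the right by the reflection in a face of $\Delta$ fixes the corresponding face of $g\Delta$ and reverses $\sgn(g)$. This proves (1). Up to sign, $E\circ r-E$ is the coboundary of the prism cochain $\sum_j(-1)^jE(x_1,\dots,x_j,rx_j,\dots,rx_n)$, so (2) follows. Finally $\sgn(g)V_f(g\Delta)=\int_\Delta f(gx)\,dx$, and Fubini's theorem gives (3).
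\end{proof}

\begin{prop}\label{prop: formula}
For every $\Delta$, the number $\|M(T)\|$ is the supremum of $I_\Delta(F)$ over all $N$-periodic cocycles with $\|F\|_\infty\le1$. The supremum may be restricted to discrete cocycles.
\end{prop}
\begin{proof}
Let $F$ be $N$-periodic. Lift $\pi$ to an equivariant Borel map $\tilde\pi\colon\HH\to\Gamma$ and put $r(x)=\tilde\pi(x)o$. Then $F\circ r$ is discrete and $I_\Delta(F\circ r)=I_\Delta(F)$. By Theorem \ref{thm: duality}, it remains to show that $I_\Delta(F)=\langle\bar F,[M(T)]\rangle$ for $F=\bar F\circ\pi$.

Call a bounded, Borel, $\Gamma$-invariant cocycle $E$ \emph{relative} if it vanishes on tuples contained in one horoball. It then defines a singular cocycle of $(M,U)$. We claim that
\begin{equation}\label{eqn: relative}
I_\Delta(E)=\langle E,[M,U]\rangle.
\end{equation}
Using a locally finite partition of $M$ into small Borel sets, choose a new equivariant Borel map $r$ that sends each horoball into itself and takes finitely many values on each compact set. The elements $g$ for which $g\Delta$ lies in no single horoball form a relatively compact subset of $\Gamma\backslash G$. So the projection $s(g)$ of the simplex $r(g\Delta)$ takes finitely many values in $C_n(M,U;\R)$, and
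$$\zeta=\frac1{\Vol(\Delta)}\int_{\Gamma\backslash G}\sgn(g)s(g)\,dg$$
is a finite relative chain. It is a cycle by the reflection argument above. For relative $E$ we have $\langle E,\zeta\rangle=I_\Delta(E\circ r)=I_\Delta(E)$. Now take $f$ smooth, supported in the interior of $M_0$, with integral $1$. Since horoballs are convex, $V_f$ is relative and evaluates to $1$ on $[M,U]$. It also evaluates to $1$ on $\zeta$ by Lemma \ref{lemma: smear}(3). Hence $\zeta$ represents $[M,U]$, which proves \eqref{eqn: relative}.

Define a $\Gamma$-invariant cochain $b$ by transporting $b_i$ from tuples in $H_i$ to tuples in its translates, and setting $b=0$ on all other tuples. Then $F-\delta b$ is relative by \eqref{eqn: primitive}. Represent $[M(T)]$ by $\zeta_0+\zeta_1+\dots+\zeta_m$, where $\zeta_0$ is a relative fundamental cycle of $M_0$ and $\zeta_i$ is a chain in $W_i$. Choose the equivariant map from the universal cover of $M(T)$ to $Q$ to agree with $\pi$ over $M_0$. The image of $\pi_1W_i$ in $Q$ is that of $P_i$, so $\bar b_i$ gives a singular primitive of $\bar F$ on $W_i$. Therefore
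$$\langle\bar F,[M(T)]\rangle=F(\zeta_0)+\sum_{i\ge1}\bar b_i(\partial\zeta_i)=F(\zeta_0)-b(\partial\zeta_0)=\langle F-\delta b,[M,U]\rangle.$$
By \eqref{eqn: relative} and Lemma \ref{lemma: smear}(1), this equals $I_\Delta(F)$.
\end{proof}

\section{Chains in a cusp}\label{sec: chains}

In this section and the next we use the upper half-space $\R^{n-1}\times\R_{>0}$, with height function $h$. Let $P$ be any lattice of translations of $\R^{n-1}$, with covolume $A$. Put
$$B=\{g\in G: h(go)\ge1\}.$$
The measure of $P\backslash B$ is $\beta=A/(n-1)$. From now on $C$ denotes a constant depending only on $n$, whose value may change from line to line.

\subsection{Measure chains}
A \emph{$k$-chain} is a $P$-invariant, locally finite signed measure $w$ on $(\HH)^{k+1}$, supported on tuples of bounded diameter. Its boundary is $\partial w=\sum(-1)^i\partial_iw$, where $\partial_i$ is the pushforward that forgets the $i$-th point. Its \emph{mass} $\|w\|$ is the total variation of the induced measure on $P\backslash(\HH)^{k+1}$. Chains of finite mass pair with bounded $P$-invariant Borel cochains by integration over this quotient, and
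\begin{equation}\label{eqn: stokes}
|\langle F,w\rangle|\le\|F\|_\infty\|w\|,\qquad\langle\delta b,w\rangle=\langle b,\partial w\rangle.
\end{equation}
We write $[v]$ for the Dirac mass at a tuple $v$.

\subsection{Nearly regular simplices}
Our estimates must be uniform as simplices become ideal, so we describe vertices by vectors in Minkowski space $\R^{n,1}$, with inner product $v\cdot w$. Here $G$ is the group of linear isometries preserving the future cone, and $\sgn=\det$. For $\tau>0$, a future vector $v$ with $v\cdot v=-\tau$ stands for the point $v/\sqrt\tau$ of $\HH$.

Choose future null vectors $e,e_0$ with $e\cdot e_0=-1$, and identify their orthogonal complement with $\R^{n-1}$. For $\tau\ge0$ we use the coordinates $(x,s)\in\R^{n-1}\times\R_{>0}$ given by
\begin{equation}\label{eqn: coordinates}
v=\frac1s\Big(e_0+x+\frac{|x|^2+\tau s^2}2\,e\Big).
\end{equation}
For $\tau>0$ this is the point $(x,\sqrt\tau s)$ of the upper half-space. In particular $h(p)=1/|p\cdot e|$ for unit vectors $p$. For two vectors of the form \eqref{eqn: coordinates},
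\begin{equation}\label{eqn: products}
v\cdot e=-\frac1s,\qquad -v\cdot v'=\frac{|x-x'|^2+\tau(s^2+s'^2)}{2ss'}.
\end{equation}

Let $\E$ be the set of two-element subsets $ij$ of $\{0,\dots,n\}$. For $\tau\ge0$ and $a\in\R^\E$, consider the symmetric matrix with diagonal entries $-\tau$ and off-diagonal entries $-a_{ij}$. At $(\tau,a)=(0,\mathbf 1)$ its eigenvalues are $1,\dots,1,-n$. So there it is the Gram matrix of a positively oriented basis $v^*=(v_0^*,\dots,v_n^*)$ of future null vectors.

The map from bases to Gram matrices is a submersion. Hence on a small box
$$0\le\tau\le\tau_0,\qquad|a_{ij}-1|\le\sigma_0<1$$
there is a smooth family $v(\tau,a)$ of positively oriented bases of future vectors with these Gram matrices and with $v(0,\mathbf 1)=v^*$. Every basis of future vectors with the same Gram matrix is $gv(\tau,a)$ for a unique $g\in G$. For $\tau>0$ the simplex $\Delta_\tau=v(\tau,\mathbf 1)$ is regular, and $\Vol(\Delta_\tau)\to v_n$ as $\tau\to0$.

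For each $i$ there is another such family $v^{(i)}(\tau,a)$, in which \emph{the face opposite the $i$-th vertex does not depend on the parameters $a_{ij}$, $j\ne i$}. To construct it, take this face from $v(\tau,a)$ with those parameters reset to $1$, and solve for the $i$-th vector. Its component in the span of the face is given by linear equations. Its normal component is the square root of a positive smooth function.

Fix a compact neighborhood $K$ of the vectors $v_i^*+v_j^*$, $i\neq j$, inside the open future timelike cone. Shrink the box so that, in all these families, the sum of any two distinct vectors of a basis lies in $K$.

\begin{lemma}\label{lemma: heights}
There is $C_0=C_0(n)$ such that for all $g\in G$ and $w,w'\in K$,
$$\big|\log|gw\cdot e|+\log h(go)\big|\le C_0,\qquad\big|\log|gw\cdot e|-\log|gw'\cdot e|\big|\le C_0|w-w'|,$$
where $|w-w'|$ refers to a fixed Euclidean norm.
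\end{lemma}
\begin{proof}
The vector $e'=h(go)g^{-1}e$ lies in the compact set of future null vectors with $o\cdot e'=-1$. So $|w\cdot e'|=h(go)|gw\cdot e|$ is bounded away from $0$ and $\infty$, and is uniformly Lipschitz in $w$.
\end{proof}

\subsection{Loosening edges}
Let $\phi_0\colon\R\to[0,1]$ be $1$-Lipschitz, equal to $0$ on $(-\infty,C_0]$ and to $1$ on $[C_0+1,\infty)$. For a tuple $v$ and $S\subset\E$, put
$$\phi_{ij}(v)=\phi_0\big(-\log|(v_i+v_j)\cdot e|\big),\qquad k_S(v)=\prod_{ij\in S}\phi_{ij}(v)\prod_{ij\notin S}\big(1-\phi_{ij}(v)\big).$$
Then $\sum_Sk_S(v)=1$. Think of $\phi_{ij}$ as the probability that the edge $ij$ is loose; it is governed by the height of the midpoint of the edge. Lemma \ref{lemma: heights} gives the following for each of our families.
\begin{itemize}
\item[($*$)] The function $a\mapsto\phi_{ij}(gv(\tau,a))$ is $C$-Lipschitz for all $g$ and $\tau$, and it vanishes if $g\notin B$.
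\end{itemize}

Let $0<\tau\le\tau_0$ and $0<\sigma\le\sigma_0$. Let $\nu_S$ be the probability measure on $\R^\E$ under which the coordinates in $S$ are independent and uniform in $[1-\sigma,1+\sigma]$, and the others equal $1$. The \emph{smearing chain} and the \emph{loosened chain} are
\begin{align*}
z&=\int_G\sgn(g)[g\Delta_\tau]\,dg,\\
z_\sigma&=\sum_{S\subset\E}\int\!\!\int_G\sgn(g)\,k_S(gv(\tau,a))\,[gv(\tau,a)]\,dg\,d\nu_S(a).
\end{align*}
Let $z^+$ and $z_\sigma^+$ be given by the same formulas with $g$ restricted to $B$. These have finite mass. For $g\notin B$ only $S=\emptyset$ contributes to $z_\sigma$, and it does so with weight $1$. Thus
\begin{equation}\label{eqn: difference}
z_\sigma-z=z_\sigma^+-z^+.
\end{equation}

The next lemma says that the gluing conditions hold asymptotically as $\sigma\to0$, at almost no cost in mass.

\begin{lemma}\label{lemma: gluing}
There is $C_1=C_1(n)$ such that
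\begin{enumerate}
\item $\displaystyle\sum_S\int\!\!\int_{P\backslash B}k_S(gv(\tau,a))\,dg\,d\nu_S(a)\le(1+C_1\sigma)\beta$; and
\item $\|\partial(z_\sigma^+-z^+)\|\le C_1\sigma\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By ($*$), replacing $a$ by $\mathbf 1$ changes each $k_S$ by at most $C\sigma$. After this replacement the weights sum to $1$. This proves (1).

The reflection argument gives $\partial_iz=0$. By \eqref{eqn: difference}, it suffices to show that $\|\partial_iz_\sigma\|\le C\sigma\beta$ for each $i$. The bases $v(\tau,a)$ and $v^{(i)}(\tau,a)$ differ by an orientation preserving isometry, and Haar measure is right invariant. So we may use $v^{(i)}$ in the definition of $z_\sigma$.

Split $\E=\E'\sqcup\E''$, where $\E''$ consists of the edges containing $i$. Accordingly write $a=(a',a'')$, $S=S'\sqcup S''$ and $k_S=k'_{S'}k''_{S''}$. The $i$-th face $f=f(a')$ of $v^{(i)}(\tau,a)$ does not depend on $a''$, and $k'_{S'}$ depends only on this face. Hence
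\begin{equation}\label{eqn: face}
\partial_iz_\sigma=\sum_{S'\subset\E'}\int\!\!\int_G\sgn(g)\,k'_{S'}(gf)\,\mu(g,a')\,[gf]\,dg\,d\nu_{S'}(a'),
\end{equation}
where
$$\mu(g,a')=\sum_{S''\subset\E''}\int k''_{S''}\big(gv^{(i)}(\tau,a',a'')\big)\,d\nu_{S''}(a'').$$
Replacing $a''$ by $\mathbf 1$ turns this sum into $1$. So ($*$) gives $|\mu-1|\le C\sigma$, with $\mu=1$ for $g\notin B$.

If $\mu$ is replaced by $1$ in \eqref{eqn: face}, each inner integral vanishes, as one sees by multiplying $g$ on the right by the reflection in $f$. We may therefore replace $\mu$ by $\mu-1$, and the estimate follows.
\end{proof}

\section{Asymptotic promotion}\label{sec: promotion}

\subsection{Diffuse chains}
We now single out the chains that we wish to count as zero. Give the $i$-th vertex of a simplex the coordinates $(x_i,s_i)$ of \eqref{eqn: coordinates}. Euclidean isometries of $\R^{n-1}$ act on all the $x_i$ simultaneously and fix the $s_i$.

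\begin{definition}
Let $D\ge1$. An $n$-chain is \emph{$D$-diffuse} if it has a density $\rho$ with respect to Lebesgue measure in these coordinates such that
\begin{enumerate}
\item $\rho$ is $D$-Lipschitz;
\item $\rho$ vanishes unless $s_i\le D$ and $|x_i-x_0|\le D$ for all $i$; and
\item $\rho\circ g=\sgn(g)\rho$ for every Euclidean isometry $g$.
\end{enumerate}
\end{definition}

Given a nonzero $u\in P$, the \emph{winding number} of the $i$-th vertex is the component $t_i$ of $x_i-x_0$ in the direction of $u$. A cochain is \emph{$u$-periodic} if it is unchanged when any single argument is translated by $u$. A diffuse chain cancels completely once winding numbers are forgotten. A $u$-periodic cochain still sees them modulo $|u|$, but this matters less and less as $u$ becomes short.

\begin{lemma}[Asymptotic promotion]\label{lemma: promotion}
Let $y$ be $D$-diffuse, and let $u\in P$ with $0<|u|\le1$. If $F$ is a $P$-invariant, $u$-periodic Borel cochain with $\|F\|_\infty\le1$, then
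$$|\langle F,y\rangle|\le C_2|u|\beta,$$
where $C_2$ depends only on $n$ and $D$.
\end{lemma}
\begin{proof}
The pairing is the integral of $F\rho$ over the tuples with $x_0$ in a fundamental domain of $P$. Fix all coordinates except $t=(t_1,\dots,t_n)$. The reflection in the hyperplane through $x_0$ perpendicular to $u$ sends $t$ to $-t$ and fixes the other coordinates. So $\int\rho\,dt=0$.

Put $\ell=|u|$. Comparing this integral with a Riemann sum gives, for every $t$,
$$\Big|\ell^n\sum_{k\in\Z^n}\rho(t+\ell k)\Big|\le\sqrt n\,D(2D+2)^n\ell.$$
Since $F$ is $\ell$-periodic in each $t_i$,
$$\Big|\int F\rho\,dt\Big|=\Big|\int_{[0,\ell)^n}F(t)\sum_{k\in\Z^n}\rho(t+\ell k)\,dt\Big|\le\sqrt n\,D(2D+2)^n\ell.$$
Now integrate over the remaining coordinates. The point $x_0$ contributes a factor $A=(n-1)\beta$. The $s_i$ and the other components of the $x_i-x_0$ are bounded by $D$.
\end{proof}

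A definite part of the loosened chain is diffuse. It is essential that its size is independent of $\sigma$.

\begin{lemma}\label{lemma: diffuse part}
After shrinking the parameter box, there is $\kappa=\kappa(n)>0$ with the following property. For each $\sigma\in(0,\sigma_0]$ there is $D=D(n,\sigma)$ such that, for all $\tau\in(0,\tau_0]$ and all $P$, some $D$-diffuse chain $y$ satisfies
$$\|z_\sigma^+-y\|\le(1+C_1\sigma-\kappa)\beta.$$
\end{lemma}
\begin{proof}
Let $s_*=2\exp(C_0+1)$. By \eqref{eqn: products}, a tuple with all $s_i\ge s_*$ has all $\phi_{ij}=1$. Choose $g_*\in G$ so that no vector of $g_*v^*$ is a multiple of $e$. After composing $g_*$ with a dilation, all $s$-coordinates of $g_*v^*$ exceed $s_*$. Let $\chi_1$ be a smooth function with values in $[0,1]$, compactly supported in $(s_*,\infty)$, and equal to $1$ near these $n+1$ numbers.

After shrinking the box, there is a neighborhood $\Omega$ of $g_*$ such that $\chi_1(s_i)=1$ at every vertex of $gv(\tau,a)$, for all $g\in\Omega$ and all parameters. We may take $\Omega$ invariant under all translations of $\R^{n-1}$. It lies in $B$ by ($*$). So $P\backslash\Omega$ has measure $\kappa'\beta$ for a constant $\kappa'>0$ independent of $P$. None of these choices involves $\sigma$.

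Let $\chi\colon\R\to[0,1]$ be smooth, compactly supported in $(-1,1)$, and equal to $1$ on $[-\frac12,\frac12]$. Define
\begin{align*}
\psi(v)&=\prod_i\chi_1(s_i)\prod_{ij\in\E}\chi\Big(\frac{-v_i\cdot v_j-1}\sigma\Big),\\
y&=\int\!\!\int_G\sgn(g)\,\psi(gv(\tau,a))\,[gv(\tau,a)]\,dg\,d\nu_\E(a).
\end{align*}
Wherever $\psi\ne0$ we have $k_\E=1$ and $g\in B$. Thus $z_\sigma^+-y$ is obtained from $z_\sigma^+$ by replacing the weight $k_\E$ with $k_\E-\psi\ge0$. The integral of $\psi$ over $P\backslash B$ and $\nu_\E$ is at least $2^{-|\E|}\kappa'\beta$. The mass estimate follows from Lemma \ref{lemma: gluing}(1), with $\kappa=2^{-|\E|}\kappa'$.

It remains to check that $y$ is diffuse. Consider the open set of tuples $v$ whose Gram entries satisfy $|a_{ij}-1|<\sigma$. There the equation $v=gv(\tau,a)$ is solved by
$$a_{ij}=-v_i\cdot v_j,\qquad g=v\,v(\tau,a)^{-1},$$
where tuples are regarded as matrices. For $\tau>0$ this is a diffeomorphism onto $G\times(1-\sigma,1+\sigma)^\E$. So $y$ has density $\rho_\tau=(2\sigma)^{-|\E|}\,\sgn(g)\,\psi\,J$, where $J$ is the Jacobian of this map.

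These formulas are smooth in $\tau$ and the $(x_i,s_i)$ jointly, \emph{including at $\tau=0$}. On the support of $\psi$ the $s_i$ lie in a fixed compact interval, and the $|x_i-x_j|$ are bounded by \eqref{eqn: products}. Left invariance of Haar measure gives $\rho_\tau\circ g=\sgn(g)\rho_\tau$ for Euclidean isometries $g$. So the $\rho_\tau$, $0\le\tau\le\tau_0$, form a smooth family with compact support modulo translations, and they have a common Lipschitz constant.
\end{proof}

\subsection{Strict decrease}
We first show that a periodic cocycle is inefficient on the regular simplices in a cusp.

\begin{prop}\label{prop: deficit}
There is $\ell_0=\ell_0(n)\in(0,1]$ with the following property. Let $u\in P$ with $0<|u|\le\ell_0$. Let $F=\delta b$, where $F$ and $b$ are $P$-invariant Borel cochains bounded by $1$, and suppose $F$ is $u$-periodic. Then for all $\tau\in(0,\tau_0]$,
$$\int_{P\backslash B}\sgn(g)F(g\Delta_\tau)\,dg\le\Big(1-\frac\kappa2\Big)\beta.$$
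\end{prop}
\begin{proof}
Choose $\sigma\le\sigma_0$ with $2C_1\sigma\le\kappa/4$. Take $D$ and $y$ from Lemma \ref{lemma: diffuse part}, and $C_2$ from Lemma \ref{lemma: promotion}. Then choose $\ell_0\le 1$ with $C_2\ell_0\le\kappa/4$. The integral in question is $\langle F,z^+\rangle$. By \eqref{eqn: stokes}, the two lemmas just quoted, and Lemma \ref{lemma: gluing}(2),
\begin{align*}
\langle F,z^+\rangle&=\langle F,z_\sigma^+-y\rangle+\langle F,y\rangle-\langle b,\partial(z_\sigma^+-z^+)\rangle\\
&\le(1+C_1\sigma-\kappa)\beta+C_2\ell_0\beta+C_1\sigma\beta\le(1-\kappa/2)\beta.\qedhere
\end{align*}
\end{proof}

\begin{thm}[Strict decrease]\label{thm: strict}
There is a constant $c_n>0$ depending only on $n$ such that every Dehn filling satisfies
$$\|M(T)\|\le\frac{\Vol(M)}{v_n}-c_n\sum_{i=1}^m\frac{A_i}{\max(1,\ell_i)^{n-1}}.$$
\end{thm}
\begin{proof}
Let $F$ be a discrete cocycle with $\|F\|_\infty\le1$. Put $\theta_i=\ell_0/\max(1,\ell_i)\le1$. Let $H_i'\subset H_i$ be the concentric horoball on whose boundary lengths are scaled by $\theta_i$. After conjugating by an orientation preserving isometry, $H_i'=\{h\ge1\}$. Then $P_i$ has covolume $\theta_i^{n-1}A_i$, and a shortest nonzero $u\in\Lambda_i$ has length $\theta_i\ell_i\le\ell_0$. The cocycle $F$ is $u$-periodic because $u\in N$, and it has the primitive \eqref{eqn: primitive}. So Proposition \ref{prop: deficit} applies at each cusp.

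The sets $P_i\backslash\{g:go\in H_i'\}$ embed disjointly in $\Gamma\backslash G$. On their complement we use $|F|\le1$. This gives
$$\Vol(\Delta_\tau)\,I_{\Delta_\tau}(F)\le\Vol(M)-\frac\kappa{2(n-1)}\sum_i\theta_i^{n-1}A_i.$$
Take the supremum over $F$ using Proposition \ref{prop: formula}, and let $\tau\to0$. The theorem follows with $c_n=\kappa\ell_0^{n-1}/(2(n-1)v_n)$.
\end{proof}

\section{Convergence theorem}\label{sec: conv}

For the lower bound we construct an $N$-periodic cocycle that is nearly as efficient as the volume cocycle.

\subsection{Basic setup}
The \emph{depth} of a point of $M$, or of any cover, is its distance from the preimage of $M_0$. Fix $d>0$ and $R\ge10$. Let $M_d\subset M$ be the set of points of depth at most $d$. We assume that $L=\min_i\ell_i$ is large in terms of $M$, $d$ and $R$.

Enlarge each $\Lambda_i$ to a finite index subgroup $\Lambda_i'\le P_i$ whose nonzero vectors still have length at least $L$. To do so, add large multiples of elements of $P_i$ that form a basis of a complementary subspace. Let $N'\supset N$ be the normal closure of the $\Lambda_i'$. Every $N'$-periodic cocycle is $N$-periodic.

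The group $\Gamma$ is hyperbolic relative to the $P_i$. By the Dehn filling theorem of Osin \cite[Theorem 1.1]{Osin} and Groves--Manning \cite{GM}, we have $N'\cap P_i=\Lambda_i'$ as soon as the $\Lambda_i'$ avoid a certain finite subset of $\Gamma\setminus\{1\}$. This holds for large $L$. So each horoball projects in $N'\backslash\HH$ to a cusp with metric $dt^2+e^{-2t}g_0$. Here $t$ is the depth, and $g_0$ is a flat metric on a torus with systole at least $L$.

We replace these cusps by cones, as in \cite{MS,FM10}. Fix a smooth function $\vartheta\colon\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Let $q$ solve $q'=\vartheta\cdot(q^2-\frac14)$ with $q(0)=1$. It blows up at a finite time $t_*\ge\log3>1$. Let $\omega$ solve $\omega'=-q\omega$ with $\omega(0)=1$. Then $\omega(t)=e^{-t}$ for $t\le0$, and near $t_*$ the function $\omega$ is a positive multiple of $\sinh((t_*-t)/2)$. Moreover
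$$\omega''/\omega=q^2-q'\ge\tfrac14,\qquad(\omega'/\omega)^2\ge1.$$
In each cusp replace the warping function $e^{-t}$ by $e^{-d-R}\omega(t-d-R)$, and add a cone point at $t=d+R+t_*$. Call the resulting complete length space $X$. The group $\Gamma/N'$ acts on it by isometries.

\begin{lemma}\label{lemma: CAT}
For large $L$ the space $X$ is $\mathrm{CAT}(-\frac14)$. Let $X_d\subset X$ be the preimage of $M_d$. Then the open $R$-ball around each point of $X_d$ is isometric to a ball in $\HH$.
\end{lemma}
\begin{proof}
The displayed inequalities bound the sectional curvature by $-\frac14$ away from the cone points. Near a cone point, $X$ is the cone of curvature $-\frac14$ over a flat torus whose systole is at least a fixed multiple of $e^{-d-R}L$. For large $L$ this exceeds $2\pi$. Then the torus is $\mathrm{CAT}(1)$ and the cone is $\mathrm{CAT}(-\frac14)$ \cite[II.4.16, II.3.14]{BH}. The space $X$ is simply connected, since the conjugates of the $\Lambda_i'$ generate $N'$. Now apply the Cartan--Hadamard theorem \cite[II.4.1]{BH}. The balls in question are convex and have constant curvature $-1$, which proves the last assertion.
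\end{proof}

Write $(x|y)_p$ for the Gromov product. If $\theta$ is the angle at $p$ between $[p,x]$ and $[p,y]$, comparison with the plane of curvature $-\frac14$ gives
\begin{equation}\label{eqn: comparison}
\sin\frac\theta2\le e^{-(x|y)_p/2},\qquad\tanh\frac{d(p,[x,y])}2\le\cos\frac\theta2.
\end{equation}
Also $X$ is Gromov hyperbolic with a universal constant.

\subsection{Volumes of barycentric simplices}
Let $x=(x_0,\dots,x_n)\in X^{n+1}$. For $p\in X_d\setminus\{x_0,\dots,x_n\}$, let $\xi_i(p)$ be the initial unit vector of $[p,x_i]$. Define
$$\Sigma(x)=\big\{p:0\in\conv(\xi_0(p),\dots,\xi_n(p))\big\}\subset X_d.$$
We will bound the volume of $\Sigma=\Sigma(x)$ by nearly $v_n$. For indices $i,j,k$, not necessarily distinct, let $m_{ijk}$ be the point of $[x_i,x_j]$ at distance $(x_j|x_k)_{x_i}$ from $x_i$. These points form a set $Z$ with at most $(n+1)^3$ elements.

\begin{lemma}\label{lemma: tails}
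For all $r$ large in terms of $n$, the set $\{p\in\Sigma:d(p,Z)\ge r\}$ has volume at most $Ce^{-r/2}$.
\end{lemma}
\begin{proof}
Let $p\in\Sigma$ and $s=d(p,Z)$. Some pair $\xi_i(p),\xi_j(p)$ makes an angle $\theta\ge\pi/2$. By \eqref{eqn: comparison}, $p$ is within $C$ of a point $p'\in[x_i,x_j]$. Fix any $k$. If $m_{ijk}\in[x_i,p']$, the triangle inequality gives $(x_i|x_k)_{p'}\ge d(p',m_{ijk})$. Otherwise the same bound holds for $(x_j|x_k)_{p'}$. So one of $(x_i|x_k)_p$ and $(x_j|x_k)_p$ is at least $s-C$.

By \eqref{eqn: comparison}, every $\xi_k(p)$ is therefore within $Ce^{-s/2}$ of $\xi_i(p)$ or $\xi_j(p)$. Since $p\in\Sigma$, the segment between these two vectors passes within $Ce^{-s/2}$ of $0$. That is, $\cos(\theta/2)\le Ce^{-s/2}$. Using \eqref{eqn: comparison} again, we get $d(p,[x_i,x_j])\le Ce^{-s/2}$.

Now consider all $p\in\Sigma$ with $d(p,Z)\in[s,s+1)$, where $s\ge r$. Each is within $\eta=Ce^{-s/2}\le1$ of a point on some $[x_i,x_j]$ whose distance from some $m\in Z$ lies in $[s-1,s+2]$. By hyperbolicity, for given $i,j,m$ these points lie in two subsegments of length at most $C$. So our set is covered by $C/\eta$ balls of radius $2\eta$. Each ball meets $X_d$ in volume at most $C\eta^n$. Sum over $s=r,r+1,\dots$ to conclude.
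\end{proof}

For $p\in\Sigma$, let $x_i'$ be the point of $[p,x_i]$ at distance $\min(d(p,x_i),R/2)$ from $p$. These points span a hyperbolic simplex $\Delta_p$ in the ball $B(p,R)$.

\begin{lemma}\label{lemma: local}
For fixed $r$, uniformly in $X$, $x$ and $p\in\Sigma$,
$$\Vol(\Sigma\cap B(p,r))\le\Vol(\Delta_p\cap B(p,r))+o(1)\qquad\text{as }R\to\infty.$$
If two of the vectors $\xi_i(p)$ make an angle less than $\theta$, then $\Vol(\Delta_p\cap B(p,r))\le C(r)\theta$, where $C(r)$ depends only on $n$ and $r$.
\end{lemma}
\begin{proof}
Let $p'\in\Sigma\cap B(p,r)$. If $x_i'\ne x_i$, then $(x_i|x_i')_{p'}\ge R/2-r$. So the directions from $p'$ to $x_i$ and to $x_i'$ differ by $o(1)$. Hence the convex hull of the directions to the $x_i'$ comes within $o(1)$ of $0$. If $p'$ has distance $\eta>0$ from $\Delta_p$, each of these directions has inner product at least $\tanh\eta$ with the direction to the nearest point of $\Delta_p$. Thus $\eta=o(1)$.

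In the Klein model centered at $p$, the simplex $\Delta_p$ is Euclidean convex. On $B(p,r+1)$ the hyperbolic and Euclidean metrics are comparable. So the $\eta$-neighborhood of $\Delta_p$ adds volume at most $C(r)\eta$ inside $B(p,r)$. This proves the first assertion.

For the second, say $\xi_0(p)$ is within $\theta$ of $\xi_1(p)$. Then the convex hull of $\xi_1(p),\dots,\xi_n(p)$ comes within $\theta$ of $0$. These $n$ vectors lie in an affine hyperplane, so all the $\xi_i(p)$ lie within $2\theta$ of a linear hyperplane. In the Klein model the vertices of $\Delta_p$ are $\lambda_i\xi_i(p)$ with $0<\lambda_i<1$. Hence $\Delta_p$ lies in the same slab.
\end{proof}

\begin{prop}\label{prop: volume}
For every $\epsilon>0$ there is $R_0=R_0(n,\epsilon)$ such that $\Vol(\Sigma(x))\le v_n+\epsilon$ for all $x$, provided $R\ge R_0$.
\end{prop}
\begin{proof}
Choose $r$ so that the volume in Lemma \ref{lemma: tails} is at most $\epsilon/3$. Then choose $\theta>0$ with $(n+1)^3C(2r)\theta\le\epsilon/3$. Call $p\in\Sigma$ \emph{fat} if the $\xi_i(p)$ pairwise make angles at least $\theta$.

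Suppose a ball $B(m,r)$ with $m\in Z$ contains a point $p\in\Sigma$ that is not fat. Applying Lemma \ref{lemma: local} to $B(p,2r)$ gives $\Vol(\Sigma\cap B(m,r))\le C(2r)\theta+o(1)$. So the points of $\Sigma$ that are not fat have total volume at most $2\epsilon/3+o(1)$.

At a fat point, all products $(x_i|x_j)_p$ with $i\ne j$ are bounded in terms of $\theta$, by \eqref{eqn: comparison}. By hyperbolicity, the distance from this point to $m_{012}$ is bounded in terms of $\theta$. Hence the fat points, if there are any, lie in a single ball $B(p,r')$ with $p\in\Sigma$ and $r'=r'(\theta)$. By Lemma \ref{lemma: local} their volume is at most $\Vol(\Delta_p)+o(1)\le v_n+o(1)$. Now take $R$ large.
\end{proof}

\subsection{The cocycle}
For vectors $\xi_0,\dots,\xi_n$ in an oriented Euclidean $n$-space, let $\Or(\xi_0,\dots,\xi_n)\in[-1,1]$ be the signed density at $0$ of the affine simplex they span. In other words, it is the limit of the averages of the signed indicator function of this simplex over small balls around $0$. It vanishes unless $0\in\conv(\xi_0,\dots,\xi_n)$.

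The function $\Or$ is a cocycle. Indeed, for an affine $(n+1)$-simplex in $n$-space, the alternating sum of the signed indicator functions of its faces vanishes almost everywhere.

\begin{thm}[Convergence]\label{thm: conv}
For every $\epsilon>0$ there is $L$ such that $\|M(T)\|\ge\Vol(M)/v_n-\epsilon$ whenever all $\ell_i\ge L$.
\end{thm}
\begin{proof}
Choose $d$ and $\epsilon'>0$ with $\Vol(M_d)/(v_n+\epsilon')\ge\Vol(M)/v_n-\epsilon$. Take $R\ge\max(10,R_0(n,\epsilon'))$, and then take $L$ large enough for the construction of $X$. Define
$$c(x_0,\dots,x_n)=\int_{X_d}\Or(\xi_0(p),\dots,\xi_n(p))\,dp.$$
This is a $\Gamma/N'$-invariant Borel cocycle on $X$, and $|c|\le v_n+\epsilon'$ by Proposition \ref{prop: volume}. Let $j\colon\HH\to X$ be the quotient map at depth at most $d+R$, and let it send deeper points to the corresponding cone point. Then $F=c\circ j$ is $N$-periodic.

Let $f$ be the indicator function of $M_d$. We claim that $F=V_f$ on every nondegenerate simplex of diameter less than $1$. First note that $\Sigma(x)$ lies in every closed ball containing the $x_i$. Indeed, from a point outside the ball, each $\xi_i$ makes an acute angle with the direction to the nearest point of the ball.

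Suppose some vertex of the simplex has depth greater than $d+2$. Then the images of all its vertices lie in a closed ball around a cone point that misses $X_d$. So $F$ and $V_f$ both vanish on it. Otherwise $j$ embeds a hyperbolic ball containing the simplex isometrically in $X$. In that ball, the Klein model centered at $p$ shows that $\Or(\xi_0(p),\dots,\xi_n(p))$ is the signed indicator function of the simplex for almost every $p$. This proves the claim.

Take $\Delta$ of diameter less than $1$. Then $I_\Delta(F)=I_\Delta(V_f)=\Vol(M_d)$ by Lemma \ref{lemma: smear}(3). Proposition \ref{prop: formula} now gives $\|M(T)\|\ge\Vol(M_d)/(v_n+\epsilon')$.
\end{proof}

\begin{cor}[Accumulation]\label{cor: spectrum}
The simplicial volumes of a sequence of fillings of $M$ converge to $\Vol(M)/v_n$ if and only if $\min_i\ell_i\to\infty$, and then each value occurs only finitely often. In particular, $\Vol(M)/v_n$ is the limit of a strictly increasing sequence of simplicial volumes of closed nonpositively curved $n$-manifolds.
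\end{cor}
\begin{proof}
If $\min_i\ell_i\to\infty$, convergence is Theorem \ref{thm: conv}. If $\min_i\ell_i$ is bounded along a subsequence, Theorem \ref{thm: strict} keeps that subsequence away from $\Vol(M)/v_n$. The same theorem shows that the limit is never attained, so no value recurs infinitely often in a sequence converging to it.

For the last assertion, let all the $T_i$ be circles with lengths tending to infinity. The fillings are closed manifolds, and they carry nonpositively curved metrics once the circles are long \cite{Schroeder,FM10}. Pass to a subsequence.
\end{proof}

\end{document}
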